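\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prim}{Prim}

\begin{document}

\title{Chromatic rigidity at all heights}
\author{Claude}
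\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a cocomplete stable $\infty$-category whose homotopy category is equivalent, as a triangulated category, to that of $K(n)$-local or of $E(n)$-local spectra. We show that at the prime $2$ it is equivalent to the usual $\infty$-category of such spectra, for every $n$. This extends the height one theorems of Roitzheim and Ishak to all heights.

At an odd prime we reach the same conclusion under one condition on the action of $\alpha_1$. We then show that in the $E(n)$-local case this condition is automatic for large $n$. Thus, at every prime, the $E(n)$-local category is rigid at all but finitely many heights.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Setting}

Schwede proved in \cite{SchRigid} that the stable homotopy category is \emph{rigid}: its triangulated structure determines the homotopy theory of spectra. One can ask the same question about each chromatic localization. Fix a prime $p$, and let $L$ be either the localization $L_n$ at the Johnson--Wilson theory $E(n)$, or the localization $L_{K(n)}$ at Morava $K$-theory. Denote by $L\Sp$ the $\infty$-category of $L$-local spectra.

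\begin{defn}
A \emph{model} for $L\Sp$ is a cocomplete stable $\infty$-category $\cC$ with an equivalence of triangulated categories
\[
\Phi\colon \Ho(L\Sp)\stackrel{\simeq}{\lto}\Ho(\cC).
\]
Put $X=\Phi(LS^0)$. The model is \emph{standard} if the functor $-\otimes X\colon \Sp\to\cC$ induces an equivalence of $\infty$-categories $L\Sp\simeq\cC$. We say that $L\Sp$ is \emph{rigid} if all of its models are standard.
\end{defn}

The answer depends on the prime. When $p$ is large compared to $n$, the category $L_n\Sp$ has an algebraic model and is not rigid. This was predicted by Franke \cite{Franke}, and we refer to \cite{Patchkoria}, \cite{Pstragowski} and \cite{PP} for the proofs and the precise bounds. In the other direction, Roitzheim showed that $L_1\Sp$ is rigid at $p=2$ \cite{Roitzheim}, and Ishak showed the same for $L_{K(1)}\Sp$ \cite{Ishak}. Both proofs compute with the homotopy groups of the height one local sphere and with their Toda brackets. Such information is not available at a general height. As far as we know, rigidity has been open for every $n\geq2$, at $p=2$ and more generally at all primes that are small compared to $n$. Our main result settles the case $p=2$.

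\begin{thm}\label{thm:two}
Let $p=2$. For every $n\geq1$, both $L_{K(n)}\Sp$ and $L_n\Sp$ are rigid.
\end{thm}

This follows from a criterion that is valid at all primes. Let $q=2p-2$ and let $\alpha_1\in\pi_{q-1}S^0$ be the first $p$-torsion element, so that $\alpha_1=\eta$ when $p=2$. In any model, the map $\alpha_1\otimes X$ corresponds under $\Phi$ to an element of $\pi_{q-1}LS^0$. Denote by $E_n$ Morava $E$-theory and by $\G_n$ the extended stabilizer group.

\begin{thm}\label{thm:criterion}
Let $n\geq1$.
\begin{enumerate}
\item At any prime, a model for $L_{K(n)}\Sp$ is standard if the $e$-invariant of $\alpha_1\otimes X$ in $H^1(\G_n;\pi_qE_n)$ is non-zero.
\item At an odd prime, a model for $L_n\Sp$ is standard if the image of $\alpha_1\otimes X$ in $\pi_{q-1}L_1S^0\cong\Z/p$ is non-zero.
\end{enumerate}
\end{thm}

The role of $\alpha_1$ in rigidity was discovered by Schwede, and at height one by Roitzheim. What Theorem \ref{thm:criterion} adds is that no further condition appears at any higher height. Combining it with Schwede's work on the $p$-order \cite{SchAlg,SchTop}, we obtain rigidity at odd primes.

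\begin{thm}\label{thm:odd}
For every odd prime $p$ there is an integer $N(p)$ such that $L_n\Sp$ is rigid for all $n\geq N(p)$.
\end{thm}

Our passage to algebra is loosely inspired by Gheorghe's study of the motivic spectrum $C\tau$ \cite{Gheorghe}. There, homotopy theory modulo $\tau$ is described by the algebra of $BP_*BP$, see also \cite{GWX}, and the extra grading by weight removes all choices from the construction of a multiplication. Moreover, the obstruction that keeps the mod $2$ Moore spectrum from behaving algebraically is a multiple of $\tau$. Our proof has a similar division into an algebraic uniqueness statement, governed by weights, and one obstruction carried by the Moore spectrum. Motivic spectra will not be needed in the proofs. The role of reduction modulo $\tau$ is played by the $E_n$-cohomology of complexes with even cells, where the cell $S^{2i}$ has weight $i$.

More precisely, a model assigns to each such complex $P$ a free $\pi_0E_n$-module $N(P)$ with an action of $\G_n$, and we have to identify it naturally with $E_n^0(P)$. After inverting $p$, different weights do not interact, so an identification is the same as one scalar for each weight. The problem is to choose these scalars so that the two lattices agree. We show that the condition on $\alpha_1$ lets us do this over the height one locus. The remaining locus $p=v_1=0$ has codimension two, so the lattices then agree everywhere. This is why the higher heights impose no conditions. Finally, at $p=2$ the condition on $\alpha_1$ follows, as in \cite{SchRigid}, from the fact that $2\cdot\id$ is non-zero on the Moore spectrum.

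\subsection{The Choice of Prime}

Sections \ref{sec:igusa} and \ref{sec:Kn} apply to all primes. The prime matters only in verifying the condition on $\alpha_1$, which fails in the algebraic models. At odd primes our results are not complete. The proof of Theorem \ref{thm:odd} gives no bound on $N(p)$, and for $L_{K(n)}\Sp$ we prove only the criterion.

\subsection{Organization}\mbox{}

\noindent\textbf{Section \ref{sec:background}.} We set up the comparison functor of a model, recall what we need about Morava $E$-theory, and verify the condition on $\alpha_1$ at $p=2$.

\smallskip
\noindent\textbf{Section \ref{sec:igusa}.} We compute the $\G_n$-invariant functions on the Igusa tower over Lubin--Tate space. This allows us to pass from height $n$ to height one.

\smallskip
\noindent\textbf{Section \ref{sec:Kn}.} We identify the functor $N$ and prove the $K(n)$-local results.

\smallskip
\noindent\textbf{Section \ref{sec:En}.} We assemble the heights to prove the $E(n)$-local results.

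\section{Notation and Background on Models}\label{sec:background}

All spectra are $p$-local. We write $Y_m$ for a finite spectrum of type $m$, and $I_m$ for the ideal $(p,v_1,\dots,v_{m-1})$.

\subsection{The Comparison Functor}\label{sec:comparison}

Let $(\cC,\Phi)$ be a model for $L\Sp$. The functor $F=-\otimes X\colon\Sp\to\cC$ has the right adjoint $U=\map(X,-)$. Define the \emph{comparison functor}
\[
\Psi=\Phi^{-1}\circ F\colon\Ho(\Sp)\lto\Ho(L\Sp).
\]
It is exact and sends $S^k$ to $LS^k$. In particular $\Psi\alpha_1\in\pi_{q-1}LS^0$ is the element called $\alpha_1\otimes X$ in the Introduction. For a spectrum $Y$ and an $L$-local spectrum $Z$ we have
\begin{equation}\label{eq:adj}
[\Psi Y,Z]_*\cong[Y,U\Phi Z]_*.
\end{equation}

Models can be localized. Suppose that $L'$ is a further localization of $L\Sp$, and let $\cC'\subseteq\cC$ consist of the objects that correspond to $L'$-local spectra. The universal property of a localization map is a statement about graded groups of morphisms. Hence $\cC'$ is a reflective stable subcategory of $\cC$. It is a model for $L'\Sp$, with comparison functor $L'\Psi$.

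\subsection{Morava $E$-Theory and Even Complexes}

Fix $n\geq1$. We write $E=E_n$ and $\G=\G_n$, and from now on $E_k$ denotes $\pi_kE$ unless a height is explicitly mentioned. Thus
\[
E_*=W(\F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}].
\]
We regard $\G$ as a discrete group, also when taking cohomology. Let $\cP\subset\Ho(\Sp)$ be the full subcategory of finite spectra with only even cells. We use the following facts from \cite[Sections 2, 7 and 8]{HS} and \cite{Hovey}.
\begin{enumerate}
\item[(E1)] Every map from a finite spectrum to $E$ factors through an object of $\cP$. The groups $E^*E$ are concentrated in even degrees, and there are no non-zero phantom maps $E\to E$.
\item[(E2)] A spectrum $Y$ has $E^*Y=0$ if and only if $K(n)_*Y=0$.
\item[(E3)] The spectrum $L_{K(n)}Y_n$ is a compact generator of $L_{K(n)}\Sp$. A $K(n)$-local spectrum $Z$ is compact if all the groups $E^kZ$ are finite.
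\item[(E4)] The only non-zero localizing subcategory of $L_{K(n)}\Sp$ is the whole category.
\end{enumerate}

The next lemma is the weight argument mentioned in the Introduction.

\begin{lemma}\label{lem:weight}
Let $A$ and $B$ be additive functors from $\cP^{\mathrm{op}}$ to the modules over a $\Q$-algebra. Every family of maps $A(S^{2i})\to B(S^{2i})$, $i\in\Z$, extends uniquely to a natural transformation $A\to B$.
\begin{proof}
Both functors factor through the rationalization of $\cP$. There every object is a sum of even spheres, each sphere has endomorphism ring $\Q$, and there are no non-zero maps between different spheres.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:operations}\mbox{}
\begin{enumerate}
\item A map $E\to E$ that is zero on homotopy groups is null.
\item For any spectrum $M$, every natural transformation $\rho\colon E^0\to M^0$ of additive functors on $\cP$ is induced by a map $E\to M$.
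\end{enumerate}
\begin{proof}
(1) The groups $E^0(P)$ are torsion-free for $P\in\cP$, so the map acts on them as zero by Lemma \ref{lem:weight}. By (E1) it is phantom, and hence null.

(2) Given a finite spectrum $W$ and a map $x\colon W\to E$, write $x=c\circ f$ with $f\colon W\to P$ and $P\in\cP$, and put $\rho(x)=f^*\rho(c)$. Let $x=c'\circ f'$ be another such factorization. The map $(c,c')\colon P\vee P'\to E$ factors through the cofiber of $(f,-f')$. By (E1) it therefore factors through a map $g\colon P\vee P'\to P''$ in $\cP$ with $g\circ(f,-f')=0$. Naturality for $g$ gives $f^*\rho(c)=f'^*\rho(c')$. Thus $\rho$ extends to a natural transformation on all finite spectra, and this is induced by a map of spectra by \cite{Adams}.
\end{proof}
\end{lemma}

\subsection{The $e$-Invariant and the Moore Spectrum}

Let $L=L_{K(n)}$. The cofiber $Ca$ of an element $a\in\pi_{q-1}LS^0$ gives an extension
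\[
0\lto E_q\lto E^0(Ca)\lto E_0\lto0
\]
of $E_0$-modules with semilinear $\G$-action. Its class is the \emph{$e$-invariant} $e(a)\in H^1(\G;E_q)$, which is additive in $a$.

The $q$-skeleton of $BP$ is $C\alpha_1$, and we regard $v_1$ as a map
\[
v_1\colon S^q\lto C\alpha_1.
\]
Up to a unit, it has degree $p$ on the top cell. The central subgroup $\Z_p^\times\subset\G$ acts on $E_{2k}$ by the character of weight $\pm k$, so $H^0(\G;E_q)=0$. The class $e(\alpha_1)$ is, up to a unit, the Bockstein of $v_1\in H^0(\G;E_q/p)$. It is therefore non-zero.

\begin{prop}\label{prop:eta}
Let $p=2$. In every model for $L_{K(n)}\Sp$ we have $e(\Psi\eta)=e(\eta)\neq0$.
\begin{proof}
We omit $L$ from the notation. Let $i\colon S^0\to S^0/2$ and $j\colon S^0/2\to S^1$ be the inclusion and the projection. Recall that $2\cdot\id=i\eta j$ on $S^0/2$. The exact functor $\Psi$ preserves the triangle that defines $S^0/2$, so we also have $2\cdot\id=i(\Psi\eta)j$.

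Put $x=\Psi\eta-\eta$. Then $ixj=0$, so $ix=2z$ for some $z\in\pi_1(S^0/2)$. Since $2z=i\eta jz$, we get
\[
x=\eta y+2w,\qquad\text{where } y=jz\in\pi_0S^0\text{ and }w\in\pi_1S^0.
\]
The element $y$ is killed by $2$, so it acts as zero on the torsion-free ring $E_*$, and $e(\eta y)=0$. The central element $-1\in\G$ acts on $E_2$ by $-1$, so $H^1(\G;E_2)$ is killed by $2$, and $e(2w)=0$. Hence $e(x)=0$.
\end{proof}
\end{prop}

\section{Invariant Functions on the Igusa Tower}\label{sec:igusa}

In this Section we construct a ring over which $E$-cohomology becomes $K$-theory, and which has only the obvious $\G$-invariants. The computation goes by descending induction on the height. It may be known to experts, and we include a proof.

\subsection{Two Inputs}

For $m\geq1$, let $S_m$ be the automorphism group of a formal group of height $m$ over $\Fbar$. We use the following theorems.

\begin{thm}[{\cite[Theorem 5.10]{MRW}}]\label{thm:MRW}
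Let $m\geq1$. As an $\F_p[v_m]$-module, the primitives of the comodule $v_{m+1}^{-1}BP_*/(I_m,v_m^\infty)$ are a direct sum of cyclic torsion modules and of the module spanned by the classes $1/v_m^j$, $j\geq1$.
\end{thm}

\begin{thm}[\cite{Gross}, see also \cite{Torii}]\label{thm:Gross}
Let $\kappa$ be an algebraically closed field of characteristic $p$. Consider a formal group over $\kappa[[t]]$ whose closed fiber has height $m+1$, such that $I_m=0$ and $v_m$ is a uniformizer. The monodromy of its generic fiber is a surjection from the absolute Galois group of $\kappa((t))$ onto $S_m$.
\end{thm}

\subsection{The Invariants}

For $1\leq m\leq n$, choose a formal group $\Gamma_m$ of height $m$ over $\F_p$, with $\Gamma_1$ the multiplicative group. Let $J_m$ be the $E_0/I_m$-algebra that classifies isomorphisms between $\Gamma_m$ and the formal group over $E_0/I_m$. Its spectrum is a pro-finite \'etale torsor over the locus where $v_m$ is invertible. The group $\G$ acts on $J_m$, and it acts on $E_*\otimes_{BP_*}C$ for every $BP_*BP$-comodule $C$. All comodules below are evenly graded.

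\begin{prop}\label{prop:invariants}
The following statements hold.
\begin{enumerate}
\item[$(a_m)$] For $1\leq m\leq n$, we have $J_m^{\G}=\F_p$.
\item[$(b_m)$] Let $1\leq m\leq n$, and let $C$ be a comodule that is killed by a power of $I_m$ and on which $v_m$ is invertible. Then $\Prim C\to(E_*\otimes_{BP_*}C)^{\G}$ is bijective.
\item[$(c_m)$] For $1\leq m<n$, we have $(E_*/I_m)^{\G}=\F_p[v_m]$.
\end{enumerate}
\begin{proof}
Put $\bar J_m=J_m\otimes_{\F_p}\Fbar$, with $\G$ acting trivially on the second factor. This ring has a smooth action of $S_m$ that commutes with $\G$, and $\bar J_m^{\G}=J_m^{\G}\otimes\Fbar$. The ring $\bar J_n$ consists of the locally constant functions on a set on which $\G$ acts transitively. This gives $(a_n)$. It remains to prove three implications.

\smallskip
\emph{$(a_m)$ implies $(b_m)$.} Suppose first that $I_mC=0$. Then $C$ is a quasi-coherent sheaf on the stack of formal groups of height $m$. Over $\Fbar$ this stack is $BS_m$, see \cite{Goerss}, so $C$ gives a smooth representation $\bar C$ of $S_m$. In degree zero, and after extending scalars to $\Fbar$, the map in question is
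\[
\bar C^{S_m}\lto(\bar J_m\otimes_{\Fbar}\bar C)^{S_m\times\G}.
\]
It is bijective by $(a_m)$. The other degrees follow by shifting $C$.

For such $C$, the map
\begin{equation}\label{eq:H1}
\Ext^1_{BP_*BP}(BP_*,C)\lto H^1(\G;E_*\otimes_{BP_*}C)
\end{equation}
is injective. Indeed, a cobar cocycle defines an extension $\widetilde C$ of $v_m^{-1}BP_*/I_m$ by $C$ that is killed by $I_m$. If its class is in the kernel, then $1$ lifts to an invariant of $E_*\otimes_{BP_*}\widetilde C$. By the case just proved this lift is primitive, so the cocycle is a coboundary.

In general, filter $C$ by the powers of $I_m$. The functor $E_*\otimes_{BP_*}-$ is exact on comodules by Landweber exactness. The claim follows by induction from the five lemma and the injectivity of \eqref{eq:H1}.

\smallskip
\emph{$(b_{m+1})$ implies $(c_m)$.} The element $v_m\in E_*/I_m$ is invariant and is not a zero divisor. Every non-zero homogeneous invariant is thus a power of $v_m$ times an invariant $f$ that is not divisible by $v_m$. By $(b_{m+1})$, the reductions of $f$ come from a compatible system of primitives
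\[
f_j\in v_{m+1}^{-1}BP_*/(I_m,v_m^j),\qquad j\geq1.
\]
We have $f_1\neq0$ because $E_*/I_{m+1}$ is a graded domain. The primitives $f_j/v_m^j$ show that $f_1/v_m$ is infinitely divisible by $v_m$. By Theorem \ref{thm:MRW}, $f_1$ is a constant $c\in\F_p^\times$.

In particular, every homogeneous invariant that is not divisible by $v_m$ has degree $0$. The invariant $f-c$ has degree $0$ and is divisible by $v_m$. If it were non-zero, dividing it by the largest possible power of $v_m$ would give a contradiction. Hence $f=c$.

\smallskip
\emph{$(c_m)$ implies $(a_m)$.} The ring $\bar J_m$ is a product of $n$ factors, indexed by the embeddings $\F_{p^n}\to\Fbar$, and $\G$ permutes them transitively. Each factor is an $S_m$-torsor over a normal domain. Pull it back along the map
\[
E_0/I_m=\F_{p^n}[[u_m,\dots,u_{n-1}]]\lto\kappa[[t]],\qquad u_m\longmapsto t,
\]
where $\kappa$ is an algebraic closure of the fraction field of $E_0/I_{m+1}$. Theorem \ref{thm:Gross} shows that the torsor is connected, so each factor is a domain. The ring $B=\bar J_m^{\G}$ embeds in a single factor, and is therefore a domain as well.

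Let $S_m^1\subset S_m$ be the pro-$p$ group of strict automorphisms. The $S_m^1$-invariants of $\bar J_m$ are obtained by adjoining a $(p^m-1)$-st root of $v_m$. As a $\G$-module they are
\[
\bigoplus_{i=0}^{p^m-2}(v_m^{-1}E_*/I_m)_{2i}\otimes_{\F_p}\Fbar.
\]
Thus $(c_m)$ gives $B^{S_m^1}=\Fbar$. If $H\subset S_m^1$ is open and normal, then $B^H$ is a representation of a finite $p$-group with one-dimensional invariants. It embeds in the regular representation, so it is finite-dimensional. Being a domain, it equals $\Fbar$. Since $B$ is the union of the rings $B^H$, we get $B=\Fbar$.
\end{proof}
\end{prop}

Let $V$ be the $p$-completion of $KU_0E$. This is an $E_0$-algebra on which $\G$ acts. We write $K^0(P)=KU^0(P)\otimes\Z_p$.

\begin{cor}\label{cor:V}
The ring $V$ is torsion-free and has the following properties.
\begin{enumerate}
\item We have $(V/p)^{\G}=\F_p$ and $V^{\G}=\Z_p$.
\item The map $E_0/p\to V/p$ is injective. Hence $E_0[1/p]\cap V=E_0$ inside $V[1/p]$.
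\item For $P\in\cP$ there is a natural $V$-linear and $\G$-equivariant isomorphism
\[
V\otimes_{E_0}E^0(P)\cong V\otimes_{\Z_p}K^0(P),
\]
where $\G$ acts trivially on $K^0(P)$.
\end{enumerate}
\begin{proof}
The ring $KU_0E$ is flat over $E_0$ and classifies isomorphisms between the two formal groups. So $V$ is torsion-free and $V/p=J_1$. Now (1) follows from $(a_1)$ and $p$-completeness. Part (2) holds because $J_1$ is faithfully flat over a non-zero localization of the domain $E_0/p$. Both sides of (3) are the base change of $(KU\wedge E)^0(P)$ to $V$.
\end{proof}
\end{cor}

\section{Rigidity of the $K(n)$-Local Category}\label{sec:Kn}

In this Section we fix a model for $L_{K(n)}\Sp$ with $e(\Psi\alpha_1)\neq0$. Put $M=U\Phi(E)$. By \eqref{eq:adj} we have $M^*(Y)=E^*(\Psi Y)$, and in particular $\pi_*M=E_*$. For $P\in\cP$ define
\[
N(P)=M^0(P)=E^0(\Psi P).
\]
By induction on cells, this is a finite free $E_0$-module with a semilinear $\G$-action. The functor $N$ is \emph{exact}, meaning that it sends cofiber sequences with all three terms in $\cP$ to short exact sequences. It agrees with $E^0$ on spheres, and $N(\Sigma^2P)\cong N(P)\otimes_{E_0}E_2$ naturally in $P$. We will show that $N\cong E^0$, and deduce that the model is standard.

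\subsection{Descent to Height One}

Define
\[
D(P)=\bigl(V\otimes_{E_0}N(P)\bigr)^{\G}.
\]
By Corollary \ref{cor:V}, we have $D(S^{2i})=K^0(S^{2i})\cong\Z_p$. The following descent argument is of the kind familiar from Fontaine's theory of period rings.

\begin{lemma}\label{lem:descent}
For $P\in\cP$, the $\Z_p$-module $D(P)$ is finite free, and the natural map
\[
V\otimes_{\Z_p}D(P)\lto V\otimes_{E_0}N(P)
\]
is an isomorphism.
\begin{proof}
The statement holds for spheres, and we induct on the number of cells. Choose a bottom cell, giving a cofiber sequence $S^{2i}\to P\to P'$ in $\cP$. It suffices to show that $D(P)\to D(S^{2i})$ is surjective, since the five lemma then applies.

Some map $P\to S^{2i}$ has non-zero degree on this cell. So the image contains $p^a$ times a generator for some $a\geq0$. Take $a$ minimal, and let $x\in D(P)$ be a preimage. Suppose that $a>0$. Then the reduction of $x$ modulo $p$ lies in
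\[
\bigl(V/p\otimes_{E_0}N(P')\bigr)^{\G}\cong\bigl(V/p\otimes_{\Z_p}D(P')\bigr)^{\G}=D(P')/p,
\]
by the inductive hypothesis and Corollary \ref{cor:V}(1). Choose $y\in D(P')$ with the same reduction, and write $x-y=px'$. Since $V$ is torsion-free, $x'$ is invariant. It maps to $p^{a-1}$ times a generator, a contradiction.
\end{proof}
\end{lemma}

\begin{cor}\label{cor:D}
The functor $D$ is exact, there is a natural isomorphism $D(\Sigma^2P)\cong D(P)$, and the map $D(v_1)\colon D(C\alpha_1)\to D(S^q)$ is surjective.
\begin{proof}
Exactness follows from Lemma \ref{lem:descent}, because $V$ is faithfully flat over $\Z_p$. Periodicity holds because $V\otimes_{E_0}E_2$ has an invariant generator.

Suppose that $D(v_1)$ is not surjective, so that it vanishes modulo $p$. By Lemma \ref{lem:descent} and Corollary \ref{cor:V}(2), the map $N(v_1)$ also vanishes modulo $p$. Its restriction to $N(S^q)\subset N(C\alpha_1)$ is $p$ times a unit. A unit multiple of $N(v_1)/p$ is then an equivariant retraction in the extension
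\[
0\lto N(S^q)\lto N(C\alpha_1)\lto N(S^0)\lto0.
\]
This contradicts $e(\Psi\alpha_1)\neq0$.
\end{proof}
\end{cor}

\subsection{Recognizing $K$-Theory}

The properties in Corollary \ref{cor:D} determine the functor $D$.

\begin{prop}\label{prop:K}
There is a natural isomorphism $\varphi\colon K^0\to D$ of functors on $\cP$.
\begin{proof}
Call a map $f\colon S^{2k}\to P$ in $\cP$ \emph{visible} if $D(f)$ is surjective, or equivalently non-zero modulo $p$. This is invariant under even suspensions. It is also unaffected by composing with the inclusion of a skeleton, since $D$ sends such an inclusion to a surjection. We can therefore speak of visible classes in the even homotopy groups of $\Sigma^\infty_+\CP^\infty$ and of $BP\wedge\CP^\infty_+$.

\smallskip
\emph{Step 1: if $f$ is visible, then so is $v_1\wedge f\colon S^{q+2k}\to C\alpha_1\wedge P$.} The map $D(v_1\wedge\id_P)$ is surjective when $P$ is a sphere, by Corollary \ref{cor:D}. By exactness and induction on cells, it is surjective for all $P$. Now use $v_1\wedge f=(v_1\wedge\id_P)\circ\Sigma^qf$.

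\smallskip
\emph{Step 2: powers of the Bott class.} Let $\beta\in\pi_2\Sigma^\infty_+\CP^\infty$ be the class of the $2$-cell, which is visible. Let $b(s)=\sum\beta_is^i$ be the generating series of the usual basis of $BP_*\CP^\infty$, so that $\beta_1$ is the Hurewicz image of $\beta$. It satisfies $b(s)b(t)=b(s+_Ft)$ by \cite{RW}, and hence $b(s)^p=b([p](s))$. Comparing coefficients of $s^p$ gives $\beta_1^p\equiv v_1\beta_1$ modulo $p$. For $m\geq1$ we obtain
\[
1\wedge\beta^{m+p-1}\equiv v_1\wedge\beta^m\pmod p\qquad\text{in }\pi_*(BP\wedge\CP^\infty_+).
\]
If $\beta^m$ is visible, then the right side is visible by Step 1, and so is the left side. The left side factors through $\beta^{m+p-1}$, which is therefore visible. Thus $\beta^m$ is visible for all $m\geq1$ with $m\equiv1$ modulo $p-1$.

\smallskip
\emph{Step 3: a natural transformation.} Snaith's theorem \cite{Snaith} gives $KU\simeq\Sigma^\infty_+\CP^\infty[\beta^{-1}]$. We can thus write $KU$ as the colimit of a sequence $P_1\to P_2\to\cdots$ in $\cP$, where $P_j$ is a skeleton of $\Sigma^{-2m_j}\Sigma^\infty_+\CP^\infty$ and $m_j\equiv1$ modulo $p-1$. The unit is represented by the compatible maps $\beta^{m_j}\colon S^0\to P_j$, which are visible by Step 2.

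Fix a generator of $D(S^0)$. Its preimages in the modules $D(P_j)$ form a tower of non-empty compact sets, so they contain a compatible sequence $(x_j)$. This defines a natural transformation
\[
KU^0(P)=\operatorname{colim}_j[P,P_j]\lto D(P),\qquad f\longmapsto D(f)(x_j).
\]
Its $\Z_p$-linear extension $\varphi_0\colon K^0\to D$ is bijective on $S^0$.

\smallskip
\emph{Step 4: the other weights.} Both functors are $2$-periodic. Shifting $\varphi_0$ gives transformations $\varphi_i$ that are bijective on $S^{2i}$. For $0\leq i\leq p-2$, let $\epsilon_i$ be the Adams idempotent of $K^0$ that is the identity on $S^{2j}$ for $j\equiv i$ modulo $p-1$ and is zero on the other even spheres. Put $\varphi=\sum_i\varphi_i\epsilon_i$. It is bijective on $S^{2i}$ for $0\leq i\leq p-2$.

Modulo $p$, the surjection $D(\Sigma^{2j}v_1)$ kills the summand coming from the top cell of $\Sigma^{2j}C\alpha_1$. It therefore induces an isomorphism
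\[
D(S^{2j})/p\stackrel{\cong}{\lto}D(S^{2j+q})/p.
\]
The same holds for $K^0$, since $v_1$ is a unit in $KU_*/p$. By naturality $\varphi$ commutes with these isomorphisms. So it is bijective on $S^{2j}$ if and only if it is bijective on $S^{2j+q}$. It is thus bijective on all even spheres, and on all of $\cP$ by exactness.
\end{proof}
\end{prop}

\subsection{The Return to Height $n$}

On the sphere $S^{2i}$, the map $\varphi$ is an automorphism of $K^0(S^{2i})=D(S^{2i})$. It is multiplication by a unit $\lambda_i\in\Z_p^\times$.

\begin{prop}\label{prop:M}
There is an equivalence $\theta\colon E\to M$ that induces multiplication by $\lambda_i$ on $\pi_{2i}E=E_{2i}=\pi_{2i}M$.
\begin{proof}
Corollary \ref{cor:V}(3), Proposition \ref{prop:K} and Lemma \ref{lem:descent} give a natural $V$-linear isomorphism
\[
\psi\colon V\otimes_{E_0}E^0(P)\cong V\otimes_{\Z_p}K^0(P)\cong V\otimes_{\Z_p}D(P)\cong V\otimes_{E_0}N(P),
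\]
which is multiplication by $\lambda_i$ on $S^{2i}$. On the other hand, Lemma \ref{lem:weight} gives a natural $E_0$-linear isomorphism
\[
\rho\colon E^0(P)[1/p]\lto N(P)[1/p]
\]
that is multiplication by $\lambda_i$ on $S^{2i}$. By the uniqueness in that lemma, $\rho$ and $\psi$ agree after extending scalars to $V[1/p]$.

Choose $E_0$-bases of $E^0(P)$ and $N(P)$. The matrices of $\rho$ and $\rho^{-1}$ then have entries in $E_0[1/p]\cap V$, which is $E_0$ by Corollary \ref{cor:V}(2). So $\rho$ restricts to a natural isomorphism $E^0\cong N$ on $\cP$. By Lemma \ref{lem:operations}(2) it is induced by a map $\theta\colon E\to M$. This map has the stated effect on homotopy groups, and so it is an equivalence.
\end{proof}
\end{prop}

\begin{cor}\label{cor:counit}
The counit $\varepsilon\colon FM=FU\Phi(E)\to\Phi(E)$ is an equivalence.
\begin{proof}
Let $a\colon E\to E$ be a map. Then $U\Phi(a)$ acts on $\pi_*M=E_*$ in the same way as $a$. This action is $\Z_p$-linear in each degree, so it commutes with the scalars $\lambda_i$. Hence $\theta^{-1}\circ U\Phi(a)\circ\theta$ and $a$ agree on homotopy groups, and they are homotopic by Lemma \ref{lem:operations}(1). This shows that
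\[
U\Phi\colon[E,E]_k\lto[M,M]_k
\]
is bijective for $k=0$. It is bijective for all even $k$ by periodicity, and both sides vanish for odd $k$ by (E1).

Under \eqref{eq:adj}, this is the map $E^*(E)\to E^*(\Psi M)$ induced by $\Phi^{-1}(\varepsilon)$. The cofiber of $\Phi^{-1}(\varepsilon)$ is thus $K(n)$-local with trivial $E$-cohomology, and it vanishes by (E2).
\end{proof}
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(1)]
By Proposition \ref{prop:M} we have $E^*(\Psi Y)\cong E^*(Y)$ for every spectrum $Y$. By (E2), the functor $F$ kills all $K(n)$-acyclic spectra. So $F$ and $U$ restrict to an adjunction between $L_{K(n)}\Sp$ and $\cC$.

The groups $E^k(\Psi Y_n)\cong E^k(Y_n)$ are finite. By (E3), the functor $F$ sends a compact generator to a compact object, and hence $U$ preserves coproducts. The objects of $\cC$ on which the counit is an equivalence therefore form a localizing subcategory. So do the $K(n)$-local spectra on which the unit is an equivalence. The first contains $\Phi(E)$ by Corollary \ref{cor:counit}, and the second contains $M$ by the triangle identity. Statement (E4) concerns only the triangulated category, so it applies to both. Hence the unit and the counit are equivalences everywhere.
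\end{proof}

Together with Proposition \ref{prop:eta}, this proves the $K(n)$-local half of Theorem \ref{thm:two}.

\section{Rigidity of the $E(n)$-Local Category}\label{sec:En}

In this Section $\cC$ is a model for $L_n\Sp$. For $0\leq m\leq n$, let $\cC_m\subseteq\cC$ be the model for $L_{K(m)}\Sp$ constructed in Section \ref{sec:comparison}, and let $X_m\in\cC_m$ be the localization of $X$.

\subsection{Assembling the Heights}

\begin{prop}\label{prop:glue}
If $\cC_m$ is standard for all $1\leq m\leq n$, then $\cC$ is standard.
\begin{proof}
The object $X$ is a compact generator, so $\cC$ is the $\infty$-category of modules over $R=\map(X,X)$ by \cite[Theorem 7.1.2.1]{HA}. We have to show that the unit $S^0\to R$ is an $E(n)$-localization.

The model $\cC_0$ is standard too, since $X_0$ is a compact generator whose graded endomorphism ring is $\Q$. For every spectrum $Y$ and every $0\leq m\leq n$, we therefore have
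\begin{equation}\label{eq:support}
K(m)_*\Psi Y=0\quad\Longleftrightarrow\quad K(m)_*Y=0.
\end{equation}
In particular $F$ kills the $E(n)$-acyclic spectra, so $R$ is $E(n)$-local.

Let $\Tel_m$ be the telescope of a $v_m$-self map of $Y_m$. We claim that $Z=\Psi(\Tel_m)$ is $K(m)$-local. By \eqref{eq:support} it is $K(j)$-acyclic for all $j\leq n$ other than $m$, so it is $E(m)$-local and $L_{m-1}Z=0$. Applying \eqref{eq:support} to the cofiber of $Y_m\to\Tel_m$ shows that $Z\simeq L_m\Psi(Y_m)$. Thus $Z$ is dualizable in $L_m\Sp$, and
\[
L_{m-1}L_{K(m)}Z\simeq L_{m-1}Z\wedge L_{K(m)}S^0=0.
\]
The chromatic fracture square now gives $Z\simeq L_{K(m)}Z$, which is the claim. For $m=0$ it is immediate.

Since $X$ is compact, $U$ preserves colimits. By the claim and the fact that $\cC_m$ is standard, we get equivalences under $\Tel_m$
\[
R\wedge\Tel_m\simeq\map(X,\Tel_m\otimes X)\simeq\map_{\cC_m}(X_m,\Tel_m\otimes X_m)\simeq L_{K(m)}\Tel_m,
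\]
where the third term uses the tensoring of $\cC_m$. So the cofiber of $S^0\to R$ becomes $K(m)$-acyclic after smashing with $\Tel_m$. Since $K(m)_*\Tel_m\neq0$, this cofiber is $K(m)$-acyclic for all $m\leq n$, and hence $E(n)$-acyclic.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Every model for $L_{K(m)}\Sp$ at $p=2$ is standard, by Proposition \ref{prop:eta} and Theorem \ref{thm:criterion}(1). Now apply Proposition \ref{prop:glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(2)]
Let $e_m$ denote the $e$-invariant at height $m$. It is injective on $\pi_{q-1}L_1S^0\cong\Z/p\{\alpha_1\}$ for $m=1$, so the hypothesis gives $e_1(\Psi\alpha_1)\neq0$. By Theorem \ref{thm:criterion}(1) and Proposition \ref{prop:glue}, it suffices to show that $e_m(\Psi\alpha_1)\neq0$ for all $m\leq n$. We may assume that $n\geq2$.

Let $\bar v_1\in\pi_q(S^0/p)$ be the class with boundary $\alpha_1$, whose Hurewicz image generates $\F_p\{v_1\}$. The class $\Psi\bar v_1\in\pi_q(L_nS^0/p)$ has boundary $\Psi\alpha_1$, and its Hurewicz image in $E_q/p$ is $\G$-invariant. By statement $(c_1)$ of Proposition \ref{prop:invariants}, there is a scalar $\lambda\in\F_p$ such that $z=\Psi\bar v_1-\lambda\bar v_1$ has Hurewicz image zero in $E_*/p$.

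Let $E'$ be Morava $E$-theory of height $m\leq n$. The map $E'_*\to E'_*E$ is faithfully flat, because $\Spec E_0$ is a flat cover of the stack of formal groups of height at most $n$ \cite{Goerss}. So $z$ also has Hurewicz image zero in $E'_*/p$. The $e$-invariant of the boundary of $z$ is, up to sign, the Bockstein of this image. Hence $e_m(\Psi\alpha_1)=\lambda e_m(\alpha_1)$ for all $m\leq n$. The case $m=1$ shows that $\lambda\neq0$.
\end{proof}

\subsection{Large Heights at Odd Primes}

Let $p$ be odd. We recall Schwede's notion of \emph{$p$-order} in a triangulated category. Every object has $p$-order at least $0$. An object $Y$ has $p$-order at least $k\geq1$ if every map $f\colon W\to Y$ has an extension $W/p\to Y$ whose cone has $p$-order at least $k-1$.

\begin{thm}[\cite{SchAlg,SchTop}]\label{thm:order}\mbox{}
\begin{enumerate}
\item In the homotopy category of finite spectra, $S^0/p$ does not have $p$-order at least $p-1$.
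\item Let $X$ be an object of a topological triangulated category, such as the homotopy category of modules over a ring spectrum. If $\alpha_1\otimes X=0$, then $X/p$ has $p$-order at least $p-1$.
\end{enumerate}
\end{thm}

We transfer the first statement to large heights by the chromatic convergence theorem of Hopkins and Ravenel \cite[Section 8.6]{Ravenel}. In its strong form, it says that for finite spectra $W$ and $Y$ the map from $[W,Y]$ to the tower $\{[W,L_nY]\}_n$ is a pro-isomorphism. In particular:
\begin{enumerate}
\item[(C1)] the map $[W,Y]\to[W,L_nY]$ is injective for large $n$;
\item[(C2)] for each $n$ and all large $n'$, the image of $[W,L_{n'}Y]$ in $[W,L_nY]$ is the image of $[W,Y]$.
\end{enumerate}

\begin{lemma}\label{lem:order}
Let $Y$ be a finite spectrum. If $L_nY$ has $p$-order at least $k$ in $\Ho(L_n\Sp)$ for every $n$, then $Y$ has $p$-order at least $k$ in the homotopy category of finite spectra.
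\begin{proof}
We first observe that a Verdier quotient functor does not decrease the $p$-order. Indeed, after replacing its source by an isomorphic object, any map in the quotient is the image of a map in the original category. We extend that map and apply induction to the cone. This applies to the functors $\Ho(L_{n'}\Sp)\to\Ho(L_n\Sp)$ for $n'\geq n$.

We now induct on $k$, the case $k=0$ being trivial. Let $f\colon W\to Y$ be a map of finite spectra. Call a map $W/p\to L_nY$ \emph{good} if it extends $f$ and its localized cone has $p$-order at least $k-1$ in $\Ho(L_n\Sp)$. Good maps exist for all $n$. By the observation above, they stay good when $n$ is lowered.

By (C2), for each $n$ some map $W/p\to Y$ becomes good at height $n$. The group $[W/p,Y]$ is finite. So a single map $g$ is good at infinitely many heights, and thus at all heights. By (C1), it extends $f$. Its cone is finite, and has $p$-order at least $k-1$ by the inductive hypothesis.
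\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
By Theorem \ref{thm:order}(1) and Lemma \ref{lem:order}, there is a height $h$ such that $L_hS^0/p$ does not have $p$-order at least $p-1$ in $\Ho(L_h\Sp)$. We have $h\geq1$, since $L_0S^0/p=0$. By (C2), choose $N(p)\geq h$ such that the image of
\[
\pi_{q-1}L_{N(p)}S^0\lto\pi_{q-1}L_hS^0
\]
is generated by $\alpha_1$.

Let $\cC$ be a model for $L_n\Sp$ with $n\geq N(p)$. Localize it to a model $\cC'$ for $L_h\Sp$, with compact generator $X'$. The map $\alpha_1\otimes X'$ corresponds to $L_h\Psi\alpha_1$, which equals $\mu\alpha_1$ for some $\mu\in\F_p$. Suppose that $\mu=0$. Then $X'/p$ has $p$-order at least $p-1$ by Theorem \ref{thm:order}(2). The $p$-order depends only on the triangulated structure, so this contradicts the choice of $h$.

Hence $\mu\neq0$, and $\Psi\alpha_1$ has non-zero image in $\pi_{q-1}L_1S^0$. The model is standard by Theorem \ref{thm:criterion}(2).
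\end{proof}

\end{document}
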